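\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=3cm,right=3cm,top=1.0in,bottom=1.0in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Gk}{\Gamma_k^+}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\KO}{\widetilde{KO}}
\newcommand{\Rp}{\mathcal{R}^+}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Wh}{Wh}

\title{A Surgery Description and a Diffeomorphism Classification\\
of Closed Conformally Flat Manifolds of Positive Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M^n,g)$, $n\geq5$, be a closed locally conformally flat manifold of
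positive scalar curvature.  If $\pi=\pi_1(M)$ is torsion-free, we prove that
$g$ is isotopic to a metric obtained from round spheres by Gromov--Lawson
surgeries, and that $M$ is determined up to diffeomorphism by $n$, $\pi$ and
one torsion class in $\KO(B\pi)$.  For $n\geq6$ the same data determine $g$
up to diffeomorphism and deformation through metrics of positive scalar
curvature.  For arbitrary fundamental groups, two such manifolds of the same
dimension have diffeomorphic finite covers if and only if their groups are
commensurable, and the singular sets of their universal covers are then
quasiconformally equivalent in $\Sn^n$.
\end{abstract}

\section{Introduction}

The curvature of a locally conformally flat metric $g$ in dimension $n\geq3$
is determined by the Schouten tensor
\[
A_g=\frac{1}{n-2}\left(\operatorname{Ric}_g-\frac{R_g}{2(n-1)}g\right).
\]
The usual positivity conditions ask that the eigenvalues of $g^{-1}A_g$ lie
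in a G\aa rding cone $\Gk=\{\sigma_1>0,\ldots,\sigma_k>0\}$.  The weakest of
them, $k=1$, is positivity of the scalar curvature.  This paper classifies
the closed manifolds that satisfy it, in terms of their fundamental groups.

Kuiper showed that the only simply connected example is the
sphere~\cite{Kuiper}.  In general, Schoen--Yau identified the universal cover
with a domain $\Sn^n\setminus\Lambda$.  The lifted metric is a complete
conformal metric with singular set $\Lambda$, and they proved
$\dim_H\Lambda\leq(n-2)/2$~\cite{SY}.  For $\Gk$ with $1<k<n/2$, Gonz\'alez
obtained
\begin{equation}
\dim_H\Lambda\leq\frac{n-2k}{2};
\label{eq:gonzalez}
\end{equation}
see \cite[Theorem~1.1]{Gonzalez}, and \cite{CHY} for $k=2$.  For smooth
singular submanifolds and constant $\sigma_k$-curvature, Li--Liu--Ma recently
lowered this bound to the threshold set by the model
$\Hh^{p+1}\times\Sn^{n-p-1}$~\cite{LLM}.  A main use of such estimates is
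topological: on a closed quotient they force a range of homotopy groups to
vanish.  They do not say what the quotient is, nor whether it must resemble
the model when it has the same fundamental group.

These questions have been answered in low dimensions.  Izeki treated singular
sets of dimension below one, which lead to virtually free
groups~\cite{Izeki1995}.  In dimension four, Ricci flow gives a classification
up to diffeomorphism~\cite{CTZ}.  The metrics are classified up to
deformation by the theorems of Marques in dimension three~\cite{Marques} and
of Chen--Huang in dimension four~\cite{ChenHuang}.  From dimension five on,
the groups need not be virtually free and $\Lambda$ may be a connected
fractal.  The results we know of in that range give restrictions on the
group~\cite{Izeki2002,Kapovich}, or concern homotopy groups, macroscopic
dimension and moduli spaces for finite groups~\cite{Deng}.

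Closed manifolds in our theorems are connected and need not be orientable.
We write $\Rp(M)$ for the space of metrics of positive scalar curvature, and
call two metrics \emph{isotopic} if they lie in one path component of
$\Rp(M)$.  Our first result is a converse to the surgery theorem of
Gromov--Lawson~\cite{GL} in the conformally flat class.

\begin{theorem}\label{thm:surgery}
Let $(M^n,g)$, $n\geq5$, be a closed locally conformally flat manifold with
$R_g>0$ and torsion-free fundamental group.  Then $M$ is the boundary of a
compact aspherical manifold $W$ with $\pi_1(M)\cong\pi_1(W)$.  Moreover, $W$
has a handle decomposition, with all indices less than $n/2$, such that $g$
is isotopic to the metric produced from round spheres by the corresponding
Gromov--Lawson surgeries.
\end{theorem}

Put $\pi=\pi_1(M)$.  We will see that exactly one class
\[
\tau(M)\in\KO(B\pi)
\]
pulls back to the stable tangent bundle under the classifying map
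$M\to B\pi$, and that this class has finite order.  It is a complete
invariant.

\begin{theorem}\label{thm:main}
Let $(M_0^n,g_0)$ and $(M_1^n,g_1)$ satisfy the hypotheses of
Theorem~\ref{thm:surgery}.  An isomorphism
$\phi:\pi_1(M_0)\to\pi_1(M_1)$ is induced by a diffeomorphism
$\Psi:M_0\to M_1$ if and only if
\[
\phi^*\tau(M_1)=\tau(M_0).
\]
If this holds and $n\geq6$, then $\Psi$ can be chosen so that $\Psi^*g_1$ is
isotopic to $g_0$.
\end{theorem}

In particular, each torsion-free group occurs for only finitely many
diffeomorphism types in each dimension.  For $n\geq6$, all conformally flat
metrics of positive scalar curvature on such a manifold lie in one path
component of the moduli space $\Rp(M)/\operatorname{Diff}(M)$.  After passing
to finite covers, both the hypothesis on torsion and the invariant $\tau$
disappear.  We call two groups commensurable if they have isomorphic
subgroups of finite index.

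\begin{theorem}\label{thm:virtual}
Let $(M_0^n,g_0)$ and $(M_1^n,g_1)$, $n\geq5$, be closed locally conformally
flat manifolds of positive scalar curvature.
\begin{enumerate}
\item[(i)] A finite cover of $M_0$ is diffeomorphic to the boundary of a
compact aspherical domain in $\Rr^{n+1}$.
\item[(ii)] $M_0$ and $M_1$ have diffeomorphic finite covers if and only if
their fundamental groups are commensurable.  In that case a quasiconformal
homeomorphism of $\Sn^n$ maps the singular set $\Lambda_0$ onto $\Lambda_1$.
If $n\geq6$, the covers and the diffeomorphism can be chosen so that the
lifted metrics are isotopic.
\end{enumerate}
\end{theorem}

These theorems apply in particular to conformally flat $\Gk$ metrics for
every $k$.  They are proved by means of one function $f$ on the hyperbolic
manifold that fills $M$, the logarithm of a Poincar\'e series.  The main
geometric observation is that \emph{every regular level set of $f$ has
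positive scalar curvature}.  The levels start as small spheres and, after
rescaling, converge to a metric in the conformal class of $g$.  We show that
crossing a critical value changes their isotopy class by one Gromov--Lawson
surgery.  The Schoen--Yau bound keeps the Morse indices below $n/2$.  In this
range two handlebodies with the same tangential homotopy type are
diffeomorphic.

Several ingredients are due to others.  The limiting metric is a variant of
Nayatani's~\cite{Nayatani}.  The Morse index bound, for the analogous
function built from a Patterson--Sullivan measure, is due to
Connell--McReynolds--Wang~\cite{CMW}, following Kapovich's bound on
homological dimension~\cite{Kapovich}.  Uniqueness of handlebodies in the
stable range is due to Mazur and Wall~\cite{Mazur,Wall}, and Belegradek used
it to prove finiteness theorems for negatively curved manifolds that are
assumed to be thickenings~\cite{Belegradek}.  The independence of the surgery
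metric from the handle decomposition is a theorem of Walsh and
Frenck~\cite{Walsh,Frenck}.

Section~2 lists the quoted results and proves the lemmas on level sets,
critical points and handlebodies.  Section~3 proves
Theorems~\ref{thm:surgery} and~\ref{thm:main} and derives finiteness and
rigidity statements.  Section~4 treats finite covers and shows that the
product model is determined, up to finite covers, by its group.

\section{Preliminaries and Basic Lemmas}

Throughout, $n\geq5$.

\subsection{Kleinian groups and surgery}\label{sec:facts}

For a discrete group $\Gamma$ of isometries of $\Hh^{n+1}$, let $\Lambda$ be
the limit set and $\Omega=\Sn^n\setminus\Lambda$.  Let $\delta\geq0$ be the
critical exponent of $\sum_\gamma e^{-s\operatorname{dist}(o,\gamma o)}$.
The group is convex cocompact if $(\Hh^{n+1}\cup\Omega)/\Gamma$ is compact.
It is then word hyperbolic, and $\delta=\dim_H\Lambda$~\cite{SullivanDensity}.
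We use the following known results.

\medskip\noindent
\textbf{(A)} A closed locally conformally flat $n$-manifold $M$ of positive
scalar curvature is conformally equivalent to $\Omega/\Gamma$, where
$\Gamma\cong\pi_1(M)$ is discrete and acts freely on $\Omega$~\cite{SY}.  The
group is convex cocompact~\cite{Izeki2002}, and
$\delta<(n-2)/2$~\cite[Corollary~3.4]{Nayatani}.  In the elementary cases
$\delta=0$.

\medskip\noindent
\textbf{(B)} A torsion-free word hyperbolic group has trivial Whitehead
group~\cite{BLR}.

\medskip\noindent
\textbf{(C)} A flat principal $SO(N,\mathbb C)$-bundle over a finite complex
becomes trivial on a finite cover.  This is the orthogonal form of the
Deligne--Sullivan theorem; see \cite{DS,SullivanHyp,Friedlander} and its use
in~\cite{Okun}.

\medskip\noindent
\textbf{(D)} Let $\Gamma_0,\Gamma_1$ be non-elementary convex cocompact
groups.  A quasiconformal homeomorphism $\Omega_0\to\Omega_1$ that conjugates
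$\Gamma_0$ to $\Gamma_1$ extends to a quasiconformal homeomorphism of
$\Sn^n$~\cite[Theorem~3.8]{Tukia}.

\medskip
We next fix the meaning of surgery on isotopy classes.  A \emph{torpedo} on
$D^m$ is a smooth metric $dt^2+b(t)^2g_{\Sn^{m-1}}$ in which $b$ is concave,
$b'''(0)<0$, and $b$ is constant near the boundary.  This constant is its
radius.  On $D^1$ we take a flat metric.  Let $N^n$ be closed, let
$\ell=n+1-j\geq3$, and let $\varphi:\Sn^{j-1}\times D^\ell\to N$ be an
embedding.  Fix $\alpha>0$, a torpedo $g^\ell_{\rm tor}$ of radius $\beta$,
and a torpedo $g^j_{\rm tor}$ of radius $\alpha$.  A metric in $\Rp(N)$ is
\emph{standard} if its pullback by $\varphi$ is
$\alpha^2g_{\Sn^{j-1}}+g^\ell_{\rm tor}$.  The space of standard metrics
includes into $\Rp(N)$ by a weak homotopy equivalence~\cite{Chernysh,EF}.
Replacing the standard piece by
\[
\bigl(D^j\times\Sn^{\ell-1},\ g^j_{\rm tor}+\beta^2g_{\Sn^{\ell-1}}\bigr)
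\]
therefore defines a map
$\mathcal S_\varphi:\pi_0\Rp(N)\to\pi_0\Rp(N_\varphi)$, where $N_\varphi$ is
the surgered manifold.  For $j=0$ one adds a disjoint round sphere.

This map does not depend on the radii or the torpedoes.  Indeed, two choices
are joined by a path, obtained by interpolating the profiles linearly.  Along
the path, insert in both $N$ and $N_\varphi$ the same long collar
$\Sn^{j-1}\times\Sn^{\ell-1}\times[0,L]$, on which the two radii vary slowly.
It has positive scalar curvature because $\ell\geq3$.

If $W^{n+1}$ is compact and has a handle decomposition with indices at most
$n-2$, composing these maps gives a class in $\pi_0\Rp(\partial W)$.  We call
it the \emph{surgery class} of the decomposition.

\medskip\noindent
\textbf{(E)} If $n\geq6$, all handle decompositions of $W$ with indices at
most $n-2$ have the same surgery class; see \cite{Walsh} and
\cite[Section~1.2]{Frenck}.

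\subsection{Level sets of a Poincar\'e series}

Let $G$ be a metric and $f$ a smooth function on an $(n+1)$-manifold.  For a
tangent hyperplane $P\subset\ker df$ with orthonormal basis
$e_1,\ldots,e_n$, put
\[
\mathcal Q(P)=2\sigma_2\bigl(\nabla^2f|_P\bigr)
+|df|^2\sum_{i\neq i'}\sec_G(e_i,e_{i'}).
\]
We call $(G,f)$ \emph{positive} if $\mathcal Q(P)>0$ and
$\tr(\nabla^2f|_P)>0$ for every such $P$.  At a critical point this is a
condition on all hyperplanes.  By the Gauss equation, the scalar curvature of
a regular level set is
\begin{equation}
R=|df|^{-2}\mathcal Q(\ker df).
\label{eq:gauss}
\end{equation}
On a compact set, positivity is preserved by $C^2$-small changes of $f$,
because the Grassmann bundle is compact.

\begin{lemma}\label{lem:series}
Let $\Gamma$ be torsion-free and convex cocompact with $\delta<(n-2)/2$.  Put
$d=\lfloor\delta\rfloor+1$, so that $d<n/2$, and let $G$ be the hyperbolic
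metric on $X=\Hh^{n+1}/\Gamma$.  There are a smooth function $f$ on $X$ and a
number $t_*$ with the following properties.
\begin{enumerate}
\item[(i)] $V=\{f\leq t_*\}$ is compact, $t_*$ is a regular value, and
$W=(\Hh^{n+1}\cup\Omega)/\Gamma$ is the union of $V$ and a collar.
\item[(ii)] On $V$, the pair $(G,f)$ is positive, and $f$ is a Morse function
with distinct critical values and all indices at most $d$.
\item[(iii)] Under the identification given by the collar, the induced metric
on $\partial V$ is isotopic to every metric of positive scalar curvature in
the conformal class of $\Omega/\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $\Hh^{n+1}$ as the future hyperboloid $\langle z,z\rangle=-1$ in
Minkowski space, and let $o$ be the last basis vector.  Let $\mathcal C$
consist of the future timelike vectors and the future null vectors lying over
$\Omega$.  Fix $s$ with $\delta<s<\min\{d,(n-2)/2\}$, and define
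\[
u_\gamma(z)=-\langle z,\gamma o\rangle,
\qquad
E(z)=\Bigl(\sum_{\gamma\in\Gamma}u_\gamma(z)^{-s}\Bigr)^{-1/s}.
\]
The vectors $\gamma o/\cosh\operatorname{dist}(o,\gamma o)$ accumulate only
at null vectors over $\Lambda$.  Hence, near any point of $\mathcal C$, the
linear function $u_\gamma$ is comparable to
$\cosh\operatorname{dist}(o,\gamma o)$, uniformly in $\gamma$.  The series
therefore converges with all derivatives.  Its sum gives a function $E$ that
is smooth, positive, $\Gamma$-invariant and homogeneous of degree one.

Radial projection identifies $\{z\in\mathcal C:E(z)=1\}/\Gamma$ with $W$.
The function $q=-\langle z,z\rangle$ on this hypersurface vanishes exactly on
$\partial W$.  There $dq$ and $dE$ are independent, since $dq\neq0$ in
Minkowski space, while $dq(z)=0$ and $dE(z)=1$.  Thus $q$ is a defining
function for $\partial W$.  Put
\[
f=\log E|_{\Hh^{n+1}},
\qquad\text{so that}\qquad q=e^{-2f}\ \text{ on }X.
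\]
This gives (i) for all large $t_*$.

On the hyperboloid, $\nabla^2u_\gamma=u_\gamma G$ and
$|du_\gamma|^2=u_\gamma^2-1$.  For $\xi_\gamma=d\log u_\gamma$ we get
\[
\nabla\xi_\gamma=G-\xi_\gamma\otimes\xi_\gamma,
\qquad
|\xi_\gamma|^2=1-u_\gamma^{-2}.
\]
Introduce the weights $w_\gamma=E^su_\gamma^{-s}$, whose sum is one.  Then
$df=\sum w_\gamma\xi_\gamma$ and $dw_\gamma=-sw_\gamma(\xi_\gamma-df)$.  Set
\[
C=\sum_\gamma w_\gamma(\xi_\gamma-df)\otimes(\xi_\gamma-df)\geq0,
\qquad
\theta=\sum_\gamma w_\gamma u_\gamma^{-2}>0.
\]
Differentiating $df$ gives
\begin{equation}
\nabla^2f=G-df\otimes df-(s+1)C,
\qquad
\tr C=1-|df|^2-\theta.
\label{eq:hessian}
\end{equation}
In particular $|df|<1$ and $1-|df|^2\geq\theta$.

Let $P\subset\ker df$ be a hyperplane, and put $c=\tr(C|_P)\leq1-|df|^2$.
Then $\nabla^2f|_P=I-(s+1)C|_P$ has trace $n-(s+1)c>0$.  Since
$\sigma_2(C|_P)\geq0$ and $\sec_G=-1$,
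\begin{align}
\mathcal Q(P)
&\geq n(n-1)-2(n-1)(s+1)c-n(n-1)|df|^2\notag\\
&\geq(n-1)(n-2s-2)\bigl(1-|df|^2\bigr)
\geq(n-1)(n-2s-2)\,\theta>0.
\label{eq:positive}
\end{align}
So $(G,f)$ is positive on $X$.

Suppose that $\nabla^2f$ has $m$ nonpositive eigenvalues at a critical point.
By \eqref{eq:hessian}, $C$ has $m$ eigenvalues that are at least $1/(s+1)$.
As $\tr C<1$, we obtain $m<s+1<d+1$, and hence $m\leq d$.  The Hessian thus
has at least $n+1-d$ positive eigenvalues near the compact critical set.  A
$C^2$-small perturbation of $f$, supported in the interior of $V$, now
gives~(ii).

For $t\geq t_*$, let $h_t$ be the metric induced by $G$ on $\{f=t\}$.  The
dilation $z\mapsto e^{-t}z$ maps this level onto $\{E=1,\ q=e^{-2t}\}$, where
the Minkowski form induces $e^{-2t}h_t$.  These metrics therefore extend
smoothly in the parameter $q$ to $q=0$.  The limit $h_\infty$ is induced on a
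section of the light cone, so it belongs to the conformal class of
$\Omega/\Gamma$.  By \eqref{eq:gauss} and \eqref{eq:positive},
\[
R(e^{-2t}h_t)\geq(n-1)(n-2s-2)\,e^{2f}\theta,
\qquad
e^{2f}\theta=E^{s+2}\sum_\gamma u_\gamma^{-s-2}.
\]
The last expression is homogeneous of degree zero, and it is continuous and
positive on the compact manifold $W$.  Hence $R(h_\infty)>0$, and $h_{t_*}$
is isotopic to $h_\infty$.  Finally, positivity of the scalar curvature of
$u^{4/(n-2)}h_\infty$ is a convex condition on $u>0$.  This proves (iii).
\end{proof}

\subsection{Crossing a critical value}

\begin{lemma}\label{lem:crossing}
Let $(G,f)$ be positive on a compact manifold $V^{n+1}=\{f\leq t_*\}$ whose
boundary is the regular level $\{f=t_*\}$.  Suppose that $f$ is a Morse
function with distinct critical values and indices at most $n-2$.  Then $V$
has a handle decomposition, with one $j$-handle for each critical point of
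index $j$, whose surgery class contains the induced metric on $\partial V$.
\end{lemma}

\begin{proof}
By \eqref{eq:gauss}, the induced metrics form an isotopy over any interval of
regular values.  It remains to cross one critical point $z_0$.  Let its index
be $j$, put $\ell=n+1-j\geq3$, and assume $f(z_0)=0$.

Let $\mathcal K$ be the set of symmetric forms on $\Rr^{n+1}$ whose
restriction to every hyperplane has eigenvalues in $\Gamma_2^+$.  It is an
open convex cone.  It contains $\diag(0_j,I_\ell)$, because each restriction
of this form is positive semidefinite of rank at least $\ell-1\geq2$.  In
Euclidean space, a regular level set of a function with Hessian in
$\mathcal K$ has positive scalar curvature.

Below, $a>0$ is a small constant.  All conditions on it depend only on $n$,
$j$ and some auxiliary functions that are chosen independently of $a$, $G$
and $f$.  We may therefore fix $a$ at the outset.

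\smallskip\noindent
\emph{Step 1: a Euclidean model.}
Choose normal coordinates $z=(x,y)\in\Rr^j\times\Rr^\ell$ at $z_0$, adapted
to the negative and positive eigenspaces of $S_0=\nabla^2f(z_0)$.  Positivity
gives $S_0\in\mathcal K$.  For small $a$, also
$S_1=2\diag(-aI_j,I_\ell)\in\mathcal K$.  The forms
$S_\lambda=(1-\lambda)S_0+\lambda S_1$, $0\leq\lambda\leq1$, are
nondegenerate and fill a compact subset of $\mathcal K$.

For small $\eta>0$, take a logarithmic cutoff $0\leq\chi\leq1$ that is
supported in $\{|z|<\eta\}$, equals one near $0$, and satisfies
$|z||D\chi|+|z|^2|D^2\chi|\leq\eta$.  Set
\[
\widetilde f=(1-\chi)f+\chi\bigl(|y|^2-a|x|^2\bigr),
\qquad
\widetilde G=(1-\chi)G+\chi G_{\rm Eucl}.
\]
Since $G-G_{\rm Eucl}=O(|z|^2)$, the curvature of $\widetilde G$ is bounded
independently of $\eta$.  On $\{|z|<\eta\}$,
\[
d\widetilde f=S_{\chi(z)}z+O(\eta|z|),
\qquad
\widetilde\nabla^2\widetilde f=S_{\chi(z)}+O(\eta).
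\]
For small $\eta$, the new pair is thus positive and has no new critical
points.  Two fixed levels on either side of $0$ are unchanged, together with
their metrics and sublevel sets.  We may therefore replace $(G,f)$ by
$(\widetilde G,\widetilde f)$.  If $j=0$, the new component of the level set
is now a round sphere, and there is nothing more to prove.  Let $j\geq1$.

Multiplying $G$ and $f$ by the same large constant preserves positivity.
After doing so, we may assume that $0$ is the only critical value in
$[-a,a]$, and that
\[
G=G_{\rm Eucl},\qquad f=|y|^2-a|x|^2
\qquad\text{on }B=\{|x|\leq5,\ |y|\leq5\}.
\]

\smallskip\noindent
\emph{Step 2: making the two levels agree outside a handle.}
Write $r=|x|$.  Fix smooth functions $\psi_\pm$ on $[0,5]$ such that
\begin{itemize}
\item $\psi_-=r^2-1$ near $[0,1]$, $\psi_->0$ on $(1,5]$, and
$\sqrt{\psi_-}$ is concave and nondecreasing on $[1,3]$;
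\item $\psi_+=1$ on $[0,3]$, and $\psi_+=\psi_-$ on $[2,5]$;
\item $\psi_\pm=r^2$ on $[4,5]$.
\end{itemize}
For $0\leq t\leq1$, put $\psi_\pm^t=(1-t)(r^2\pm1)+t\psi_\pm$.  Define
$V_\pm^t$ to be
\[
\bigl\{|y|^2\leq a\psi_\pm^t(r)\bigr\}\ \text{ inside }B,
\qquad
\bigl\{f\leq\pm(1-t)a\bigr\}\ \text{ outside }B.
\]
The two descriptions agree where $4\leq r\leq5$.  For small $a$, both are
empty near $|y|=5$ in $B$.

Zero is a regular value of $|y|^2-a\psi_\pm^t(r)$.  Indeed, $\psi_+^t>0$,
while $\psi_-^t$ has only a simple zero at $r=1$.  The Hessian of this
function is $2\diag(0_j,I_\ell)+O(a)$, which lies in $\mathcal K$.  Outside
$B$, the boundary of $V_\pm^t$ is a regular part of a level set of $f$.  So
$\partial V_\pm^t$ is a smooth family of closed hypersurfaces of positive
scalar curvature.  By isotopy extension, we may replace
$V_\pm^0=\{f\leq\pm a\}$ by $V_\pm=V_\pm^1$.

The domains $V_+$ and $V_-$ differ only in the part $r\leq2$ of $B$.  There
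$V_+$ is obtained from $V_-$ by attaching a rotationally symmetric $j$-handle
with core $\{y=0,\ r\leq1\}$.  In the part $r\leq3$ of $B$, the boundaries
and their metrics are
\begin{align*}
\partial V_-&:\quad\Sn^{j-1}\times D^\ell,
&&r^2g_{\Sn^{j-1}}+g_{\rm cap},\\
\partial V_+&:\quad D^j\times\Sn^{\ell-1},
&&dr^2+r^2g_{\Sn^{j-1}}+a\,g_{\Sn^{\ell-1}}.
\end{align*}
Here $g_{\rm cap}$ is the metric of the convex hypersurface
\[
\bigl\{(r,y):|y|^2=a\psi_-(r),\ 1\leq r\leq3\bigr\}\subset\Rr\times\Rr^\ell.
\]
It is a torpedo of radius $\sqrt a$, cylindrical for $r\geq2$.

\smallskip\noindent
\emph{Step 3: removing the warping.}
Fix a smooth positive function $\alpha$ on $[1,3]$ with $\alpha=1$ on
$[1,5/2]$ and $\alpha=r$ near $3$.  On $\partial V_-$, consider the metrics
\[
\alpha_t^2g_{\Sn^{j-1}}+g_{\rm cap},
\qquad
\alpha_t=(1-t)r+t\alpha(r).
\]
The cap has principal curvatures $\kappa_1\geq0$ and, with multiplicity
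$\ell-1$,
\[
\kappa_2=\bigl(a\psi_-+\tfrac14a^2(\psi_-')^2\bigr)^{-1/2}\geq(2a)^{-1/2}.
\]
Let $H=\kappa_1+(\ell-1)\kappa_2$.  Since $\ell\geq3$,
\[
R_{\rm cap}=(\ell-1)\kappa_2\bigl(2\kappa_1+(\ell-2)\kappa_2\bigr)
\geq\kappa_2H.
\]
As $r$ is a Euclidean coordinate, $|dr|\leq1$ and $|\Delta r|\leq H$ on the
cap.  The scalar curvature of the warped product is therefore
\[
R_{\rm cap}-2(j-1)\frac{\Delta\alpha_t}{\alpha_t}
+(j-1)(j-2)\frac{1-|d\alpha_t|^2}{\alpha_t^2}
\geq\kappa_2H-C_0(1+H),
\]
with $C_0$ independent of $a$.  This is positive for small $a$, because
$H\geq\kappa_2\geq(2a)^{-1/2}$.

On $\partial V_+$, deform the flat metric of $D^j=\{r\leq3\}$ linearly to a
fixed metric that equals $dr^2+\alpha^2g_{\Sn^{j-1}}$ for $r\geq2$ and is a
torpedo $g^j_{\rm tor}$ of radius one for $r\leq5/2$.  The products with
$a\,g_{\Sn^{\ell-1}}$ have positive scalar curvature for small $a$.

Both deformations are supported in $r<3$.  The two final metrics agree
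outside the part $r\leq2$ of $B$.  In the part $r\leq5/2$, they are
\[
g_{\Sn^{j-1}}+g_{\rm cap}
\qquad\text{and}\qquad
g^j_{\rm tor}+a\,g_{\Sn^{\ell-1}}.
\]
The first is standard, and the second is the result of surgery on it.  Thus
$\mathcal S_\varphi$, for the attaching map $\varphi$ of the handle, sends
the class of the lower level to that of the upper level.
\end{proof}

\subsection{Handlebodies in the stable range}

The next lemma is due to Mazur and Wall~\cite{Mazur,Wall}.  We include the
proof in the form that we need.

\begin{lemma}\label{lem:thickening}
Let $W_0,W_1$ be compact connected $(n+1)$-manifolds, each having a handle
decomposition with indices at most $d$, where $2d\leq n$.
\begin{enumerate}
\item[(i)] Let $Y$ be an $(n+1)$-manifold without boundary.  A map
$h:W_0\to Y$ for which $h^*TY$ is stably isomorphic to $TW_0$ is homotopic to
an embedding.
\item[(ii)] If $\Wh(\pi_1W_0)=0$, a homotopy equivalence $h:W_0\to W_1$ for
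which $h^*TW_1$ is stably isomorphic to $TW_0$ is homotopic to a
diffeomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The manifold $W_0$ has the homotopy type of a $d$-complex, and the
bundles have rank $n+1>d$.  They are therefore isomorphic.  Since $W_0$ is
not closed, Hirsch's immersion theorem~\cite{Hirsch} deforms $h$ to an
immersion $\iota$.

Let $\Theta_t$ be the downward gradient flow of a Morse function that gives
the handle decomposition.  The compact set $K=\bigcap_{t\geq0}\Theta_t(W_0)$
is the union of the descending manifolds of the critical points.  These are
finitely many injectively immersed open discs of dimension at most $d$.
Because $2d<n+1$, transversality makes a generic small perturbation of
$\iota$ injective on $K$.  It is still an immersion, so it embeds a
neighborhood $U$ of $K$.  For large $t$ we have $\Theta_t(W_0)\subset U$, and
$\iota\circ\Theta_t$ is the required embedding.

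(ii) Use (i) to embed $W_0$ in the interior of $W_1$ by a map homotopic to
$h$.  Let $Z$ be the closure of the complement.  The dual handles of $W_i$
have index at least $n+1-d\geq3$.  Hence $\partial W_i$ is connected and
$\pi_1(\partial W_i)\cong\pi_1(W_i)$.  Van Kampen's theorem gives
$\pi_1(Z)\cong\pi_1(W_1)=:\pi$, so both boundary components of $Z$ include by
isomorphisms on $\pi_1$.  By excision,
\[
H_*(Z,\partial W_0;\Zz\pi)=H_*(W_1,W_0;\Zz\pi)=0.
\]
Duality gives the same for $(Z,\partial W_1)$.  Thus $Z$ is an $h$-cobordism
of dimension $n+1\geq6$.  Since $\Wh(\pi)=0$, the $s$-cobordism theorem shows
that it is a collar.
\end{proof}

\section{The surgery description and the classification}

\subsection{Proofs of Theorems~\ref{thm:surgery} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
By (A), $M$ is the boundary of $W=(\Hh^{n+1}\cup\Omega)/\Gamma$, where
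$\Gamma\cong\pi_1(M)$ is torsion-free and convex cocompact with
$\delta<(n-2)/2$.  The interior of $W$ is a complete hyperbolic manifold, so
$W$ is aspherical with fundamental group $\Gamma$.  Let $f$ and $V$ be given
by Lemma~\ref{lem:series}.  The indices of $f$ are at most $d<n/2\leq n-2$.
Lemma~\ref{lem:crossing} gives a handle decomposition of $V$ whose surgery
class contains the induced metric on $\partial V$.  The collar identifies $V$
with $W$, and by Lemma~\ref{lem:series}(iii) this class contains $g$.
\end{proof}

\begin{lemma}\label{lem:tau}
Under the hypotheses of Theorem~\ref{thm:surgery}, the classifying map
$c:M\to B\pi$ has a right homotopy inverse.  There is a unique
$\tau(M)\in\KO(B\pi)$ with $c^*\tau(M)=[TM]$.  It is the class of $TW$, and
it has finite order.
\end{lemma}

\begin{proof}
We may take $B\pi=W$, with $c$ the inclusion.  The dual handles have index at
least $n+1-d$, so the pair $(W,M)$ is $(n-d)$-connected.  Since $W$ has the
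homotopy type of a $d$-complex and $d\leq n-d$, its identity map deforms into
$M$.  This is a right homotopy inverse of $c$, and so $c^*$ is injective.  As
$TW|_M=TM\oplus\Rr$, the class $[TW]$ has the required property.

The Pontryagin forms of a hyperbolic metric vanish.  On a finite complex, the
Pontryagin character is injective on $\KO\otimes\mathbb Q$.  Hence $[TW]$ has
finite order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that a diffeomorphism $\Psi$ induces $\phi$.  Then
$c_1\circ\Psi\simeq B\phi\circ c_0$, and so
\[
c_0^*\phi^*\tau(M_1)=\Psi^*[TM_1]=[TM_0].
\]
The uniqueness in Lemma~\ref{lem:tau} gives $\phi^*\tau(M_1)=\tau(M_0)$.

Conversely, assume this equality, and let $W_0,W_1$ be the manifolds of
Theorem~\ref{thm:surgery}.  They are aspherical, so $\phi$ is induced by a
homotopy equivalence $h:W_0\to W_1$.  By Lemma~\ref{lem:tau}, $h^*TW_1$ is
stably isomorphic to $TW_0$.  The Whitehead group vanishes by (B).
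Lemma~\ref{lem:thickening}(ii) now gives a diffeomorphism $\Phi:W_0\to W_1$
homotopic to $h$.  Its restriction $\Psi:M_0\to M_1$ induces $\phi$.

Let $n\geq6$.  Theorem~\ref{thm:surgery} provides a handle decomposition of
$W_0$ whose surgery class contains $g_0$.  Pulling back the decomposition of
$W_1$ by $\Phi$ gives a second one, whose surgery class contains $\Psi^*g_1$.
All indices are at most $n-2$.  By (E), the two classes are equal.
\end{proof}

\subsection{Finiteness and rigidity}

\begin{corollary}\label{cor:finite}
Let $\pi$ be torsion-free and $n\geq5$.  Consider the closed $n$-manifolds
with fundamental group $\pi$ that admit a locally conformally flat metric of
positive scalar curvature, and suppose that there is at least one.
\begin{enumerate}
\item[(i)] The number of their diffeomorphism types is at most the order of
the torsion subgroup of $\KO(B\pi)$.  This bound is finite and independent of
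$n$.
\item[(ii)] If $n\geq6$, all such metrics on one of these manifolds $M$ lie
in one path component of $\Rp(M)/\operatorname{Diff}(M)$.
\item[(iii)] Suppose that $n\leq8$, or that one of these manifolds has a
locally conformally flat $\Gk$ metric with $k\geq2$ and $0<n-2k\leq5$.  Then
any two of them that are homotopy equivalent are diffeomorphic.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $B\pi$ has the homotopy type of a finite complex, $\KO(B\pi)$ is
finitely generated.  So (i) follows from Theorem~\ref{thm:main} and
Lemma~\ref{lem:tau}.  For (ii), note that $\tau(M)$ does not depend on the
metric, and apply Theorem~\ref{thm:main} with $\phi$ the identity.

In (iii) we have $\delta<3$ for one of the manifolds, by (A) or by
\eqref{eq:gonzalez}.  Hence $d\leq3$, and $B\pi$ has the homotopy type of a
$3$-complex.  Stable vector bundles over it are determined by $w_1$ and
$w_2$.  By Wu's formula, a homotopy equivalence of closed manifolds preserves
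the Stiefel--Whitney classes.  The map $c^*$ is injective on cohomology by
Lemma~\ref{lem:tau}.  The induced isomorphism of fundamental groups therefore
preserves $\tau$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Finite covers and the product model}

\subsection{Arbitrary fundamental groups}

\begin{proof}[Proof of Theorem~\ref{thm:virtual}]
By (A) and Selberg's lemma, $\pi_1(M_i)$ has a torsion-free subgroup of
finite index that preserves the orientation of $\Hh^{n+1}$.  Let $W$ be the
manifold of Theorem~\ref{thm:surgery} for such a subgroup.  The hyperboloid
model identifies $TW\oplus\Rr$ with the flat bundle of Minkowski spaces.
Extend the structure group by
\[
SO_0(n+1,1)\subset SO(n+2,\mathbb C).
\]
On maximal compact subgroups this is the standard inclusion
$SO(n+1)\subset SO(n+2)$.  By (C), $TW\oplus\Rr$ becomes trivial on a finite
cover.  Thus $M_i$ has a finite cover $M_i'$ with torsion-free fundamental
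group and $\tau(M_i')=0$.  Every finite cover of $M_i'$ has the same two
properties.

The manifold $W$ belonging to $M_0'$ has stably trivial tangent bundle.  By
Lemma~\ref{lem:thickening}(i), it embeds in $\Rr^{n+1}$.  This proves (i).

Manifolds with diffeomorphic finite covers have commensurable fundamental
groups.  Conversely, if the groups are commensurable, then so are
$\pi_1(M_0')$ and $\pi_1(M_1')$.  We therefore find finite covers
$M_i''\to M_i'$ with isomorphic fundamental groups.  Both have $\tau=0$, so
Theorem~\ref{thm:main} gives a diffeomorphism $\Psi:M_0''\to M_1''$.  For
$n\geq6$, it can be chosen so that the lifted metrics are isotopic.

Passing to a subgroup of finite index does not change the limit set.  The map
$\Psi$ lifts to an equivariant diffeomorphism $\Omega_0\to\Omega_1$, which is
quasiconformal because the quotients are compact.  If the groups are
non-elementary, (D) extends it to a quasiconformal homeomorphism of $\Sn^n$.
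The extension maps $\Lambda_0$ onto $\Lambda_1$.  If the groups are
elementary, the two limit sets are both empty or both consist of two points,
and a M\"obius transformation suffices.
\end{proof}

\subsection{Topological uniqueness of the model}

The complement of a round $\Sn^p$ in $\Sn^n$ is conformal to
$\Hh^{p+1}\times\Sn^{n-p-1}$, the model behind the threshold of~\cite{LLM}.
Its compact quotients can be recognized from their groups, with no regularity
assumption on the singular set.

\begin{corollary}\label{cor:model}
Let $(M^n,g)$, $n\geq5$, be closed and locally conformally flat with $R_g>0$.
Let $N$ be a closed aspherical smooth manifold of dimension $p+1\geq2$.
\begin{enumerate}
\item[(i)] If $\pi_1(M)\cong\pi_1(N)$, then $M$ is diffeomorphic to a linear
$\Sn^{n-p-1}$-bundle over $N$.
\item[(ii)] Suppose that $N$ is hyperbolic and that $\pi_1(M)$ is
commensurable with $\pi_1(N)$.  Then a finite cover of $M$ is diffeomorphic
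to $N'\times\Sn^{n-p-1}$, for a finite cover $N'$ of $N$.  The singular set
$\Lambda$ is the image of a round $\Sn^p$ under a quasiconformal
homeomorphism of $\Sn^n$.  If $n\geq6$, the identification can be chosen so
that the lift of $g$ is isotopic to the product metric.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The group is torsion-free, and $W\simeq N$.  Since
$H_{p+1}(N;\Zz/2)\neq0$, we have $p+1\leq d<n/2$.  In particular
$n-p>p+1$, so the stable class $\tau(M)-[TN]$ is represented by a vector
bundle $\xi$ of rank $n-p$ over $N$.  Its disc bundle $D(\xi)$ has a handle
decomposition with indices at most $p+1$, and its stable tangent class is
$\tau(M)$.  Lemma~\ref{lem:thickening}(ii) gives $W\cong D(\xi)$.

(ii) The dimension count in (i), applied to finite covers, gives $p+1<n/2$.
The product $N\times\Sn^{n-p-1}$ is locally conformally flat, with scalar
curvature $(n-1)(n-2p-2)>0$ and singular set a round $\Sn^p$.  Its
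fundamental group is $\pi_1(N)$, and its finite covers are the products
$N'\times\Sn^{n-p-1}$.  Apply Theorem~\ref{thm:virtual}(ii).
\end{proof}

\begin{remark}[Scope of the classification]
By (A) and Nayatani's criterion, the groups that occur in
Theorem~\ref{thm:main} are exactly the torsion-free convex cocompact groups
of isometries of $\Hh^{n+1}$ with $\delta<(n-2)/2$.  We do not characterize
these groups algebraically, nor do we determine which torsion classes occur
as $\tau$.  When the group has torsion, the hyperbolic filling is an
orbifold, and our classification holds only up to finite covers.  The
isotopies run through metrics of positive scalar curvature that need not be
conformally flat or lie in $\Gk$.  The restriction $n\geq6$ in the uniqueness
statements for metrics comes only from (E).
\end{remark}

\end{document}
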